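\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Hele-Shaw problem at critical regularity]{The capillarity-driven Hele-Shaw problem at critical regularity: existence, unconditional uniqueness, and nonexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Besov spaces $B^s_{p,q}$, $1\le p<\infty$, in which the two-dimensional one-phase Hele-Shaw problem with surface tension is locally solvable. If $s>1+1/p$, or if $s=1+1/p$ and $q<\infty$, then every Jordan curve of this class satisfying an arc-chord condition evolves into smooth curves, and no other weak solution has the same initial value. In all remaining cases solvability fails: we construct a bi-Lipschitz Jordan curve, smooth except at one point, from which no classical solution starts. The positive results follow from a theorem on Reifenberg flat curves and from a relative energy inequality that remains effective up to the initial time.
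\end{abstract}

\subjclass[2020]{35A01; 35A02; 35K59; 35R37; 76D27}
\keywords{Hele-Shaw problem; Surface tension; Critical spaces; Weak-strong uniqueness; Nonexistence}

\maketitle

\section{Introduction and main results}

A drop of viscous liquid between two close parallel plates is modelled by a bounded domain $\Om(t)\subset\R^2$. Its velocity $v$ is divergence free and is related to the pressure $u$ by Darcy's law $v=-\nabla u$. The boundary $\Ga(t)=\p\Om(t)$ is carried by the flow, and capillarity makes the pressure on $\Ga(t)$ equal to the curvature $\kappa$, which is positive for discs. With $\nu$ the outer unit normal and $V$ the normal velocity, one obtains the Hele-Shaw problem
\begin{subequations}\label{PB}
\begin{equation}\label{PB1}
\left.
\begin{aligned}
\Delta u&=0&&\text{in }\Om(t),\\
u&=\kappa&&\text{on }\Ga(t),\\
V&=-\p_\nu u&&\text{on }\Ga(t)
\end{aligned}
\right\}
\end{equation}
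for $t>0$. Its energy is the perimeter $P$, and we impose the initial condition in the energy topology:
\begin{equation}\label{IC}
|\Om(t)\triangle\Om_0|\to0\quad\text{and}\quad P(\Om(t))\to P(\Om_0)\in(0,\infty]\qquad\text{as }t\to0.
\end{equation}
\end{subequations}

For smooth data, problem \eqref{PB} was solved in \cite{DR,CP,ES}. Later work lowered the required regularity towards the level singled out by the scaling $\Om(t)\mapsto\lambda^{-1}\Om(\lambda^3t)$. Nguyen \cite{Ng} treated graphs in all subcritical Sobolev spaces; see \cite{DK} for small global solutions. For drops, Matioc and Walker \cite[Theorem 1.1]{MW} proved local well-posedness and smoothing when $\Ga_0=\{\rho_0(\vartheta)e^{i\vartheta}\}$ with $0<\rho_0\in H^{r}(\bT)$, $r\in(3/2,2)$. Their uniqueness statement concerns star-shaped solutions which are H\"older continuous in time with values in a subcritical space.

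Less is known at the critical level. Chen, Hu, and Nguyen reached Lipschitz and Zygmund type classes for the two-phase Muskat problem with equal viscosities \cite{CHN1,CHN2}, and came within a logarithm of $C^1$ for different viscosities \cite{CHN3}. For the one-phase problem, Agrawal and Patel \cite{AP} constructed self-similar solutions issuing from almost flat corners. Uniqueness among weak solutions was proved for the related Mullins--Sekerka flow in \cite{FHLS}, for a reference solution that is smooth up to $t=0$.

In this paper we extend the existence, uniqueness, and smoothing assertions of \cite[Theorem 1.1]{MW} to large critical data, we remove the assumption of star-shapedness, and we prove uniqueness without any regularity condition on the competing solution. We then show that the resulting range of spaces cannot be enlarged.

\subsection*{Main results}
A \emph{classical solution} is a smooth family $\Om(t)$, $0<t<T$, of smooth Jordan domains satisfying \eqref{PB}. \emph{Weak solutions} are defined in Section~\ref{S2}. They are families of sets of finite perimeter which obey the energy inequality, and they may have any topology and hidden boundary. Let $\cJ^s_{p,q}$ be the set of Jordan domains whose boundary has a continuous parametrization $\gamma\in B^s_{p,q}(\bT,\R^2)$ with
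\begin{equation}\label{AC}
|\gamma(a)-\gamma(b)|\ge c_\gamma|a-b|,\qquad a,b\in\bT,
\end{equation}
for some $c_\gamma>0$.

\begin{thm}\label{MT1}
Let $s>0$, $1\le p<\infty$, and $1\le q\le\infty$.
\begin{itemize}
\item[(i)] Assume that $s>1+1/p$, or that $s=1+1/p$ and $q<\infty$. Then, for each $\Om_0\in\cJ^s_{p,q}$, problem \eqref{PB} has exactly one maximal classical solution, and
\[
t^{1/3}\|\kappa(t)\|_\infty+t^{-1/3}d_H(\Ga(t),\Ga_0)\to0\qquad\text{as }t\to0,
\]
where $d_H$ is the Hausdorff distance. Every weak solution with initial value $\Om_0$ coincides with it as long as both exist.
\item[(ii)] For all other $(s,p,q)$ there is $\Om_0\in\cJ^s_{p,q}$ for which \eqref{PB} has no classical solution on any interval $(0,T)$.
\end{itemize}
\end{thm}

\begin{rem}
The map $\gamma(\vartheta)=\rho_0(\vartheta)e^{i\vartheta}$ satisfies \eqref{AC} if $\rho_0>0$. Hence (i) applies to the data of \cite{MW} and to all positive $\rho_0\in H^{3/2}(\bT)$, whose slope may be unbounded. Condition \eqref{IC} holds whenever parametrizations converge in $W^1_1(\bT)$, so in particular when they converge in $B^s_{p,q}$ with $s>1$. The solutions of \cite{MW} are therefore the only weak solutions with their initial values.
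\end{rem}

Part (i) is a consequence of a geometric result. A domain $\Om$ is \emph{$(\delta,R)$-flat} (in the sense of Reifenberg) if for all $x\in\p\Om$ and $0<r\le R$ there is a unit vector $e$ such that
\[
\{y\in B_r(x):(y-x)\cdot e<-\delta r\}\subset\Om\cap B_r(x)\subset\{y:(y-x)\cdot e<\delta r\}.
\]
This admits $C^1$-curves, curves with small corners, and some nonrectifiable curves. For $\sigma\in(0,1]$ we also consider the following quantitative lower semicontinuity property:
\begin{equation}\label{Q}
P(\Om_0)\le P(F)+C_{\Om_0}|F\triangle\Om_0|^\sigma\qquad\text{for all measurable }F\subset\R^2.
\end{equation}
It implies $P(\Om_0)<\infty$.

\begin{thm}\label{MT2}
There are absolute constants $0<\delta_1<\delta_0$ and $c,C>0$ with the following properties. Let $\Om_0$ be a $(\delta,R)$-flat Jordan domain with $\delta\le\delta_1$.
\begin{itemize}
\item[(i)] There is a classical solution on $(0,cR^3]$ such that $\Om(t)$ is $(\delta_0,R/2)$-flat and
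\[
t^{1/3}\|\kappa(t)\|_\infty+t^{-1/3}d_H(\Ga(t),\Ga_0)\le C\delta .
\]
\item[(ii)] It is the only classical solution which, for some $R'>0$, is $(\delta_0,R')$-flat along a sequence of times tending to $0$. If $(\delta,R)$-flat Jordan domains $\Om_0^j$ satisfy $|\Om_0^j\triangle\Om_0|+d_H(\Ga^j_0,\Ga_0)\to0$, then $\Ga^j(t)\to\Ga(t)$ in $C^7$ for $0<t\le cR^3$.
\item[(iii)] If \eqref{Q} holds and $\delta\le\sigma\delta_1$, then every weak solution with initial value $\Om_0$ coincides with its maximal continuation as long as both exist.
\end{itemize}
\end{thm}

Part (ii) of Theorem~\ref{MT1} is contained in the first half of the next result. The second half concerns the star-shaped formulation used in \cite{MW}.

\begin{thm}\label{MT3}
\
\begin{itemize}
\item[(i)] There is a bi-Lipschitz map $\gamma:\bT\to\R^2$, smooth except at one point and belonging to $B^{1+1/p}_{p,\infty}$ for all $1\le p<\infty$, such that \eqref{PB} with $\Ga_0=\gamma(\bT)$ has no classical solution.
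\item[(ii)] There is a positive Lipschitz function $\rho_0$, belonging to the same spaces and hence to $H^r(\bT)$ for all $r<3/2$, such that \eqref{PB} with $\Ga_0=\{\rho_0(\vartheta)e^{i\vartheta}\}$ has no classical solution that is star-shaped with respect to the origin.
\end{itemize}
\end{thm}

\begin{rem}
For critical data we do not assert continuity in time in the Besov norm, differentiable dependence on the data, or preservation of star-shapedness. We also leave open whether \eqref{Q} can be weakened to $P(\Om_0)<\infty$, and whether the curve in Theorem~\ref{MT3}~(i) can be chosen to be locally a Lipschitz graph.
\end{rem}

The solution in Theorem~\ref{MT2} is obtained from an estimate at the length scale $t^{1/3}$, where the curve is a small graph and the maximum principle controls the pressure generated far away. Reifenberg flat initial data were used by Hershkovits \cite{He} for the mean curvature flow, and scale-invariant estimates for rough graphs appear in \cite{KL}.

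For uniqueness we use the calibration approach to relative energies of \cite{FH,FHLS}. We add an $H^{-1}$-term at a scale proportional to $t^{1/3}$ and obtain an inequality $\cE'\le C\delta\,\cE/t$. Condition \eqref{Q} supplies a power of $t$ that compensates for the singular coefficient. A similar compensation is used for the Navier--Stokes equations in \cite{Ch,Ba}.

For Theorem~\ref{MT3}~(i) we insert into a smooth curve a sequence of shrinking keyholes whose walls are forced to cross. As in the work on splash singularities \cite{CCFGG,CCFG}, the two walls are separated by passing to the Riemann surface of a square root.

\subsection*{Outline}
Section~\ref{S2} fixes notation, and Section~\ref{S3} contains the a priori estimate. Theorem~\ref{MT2} is proved in Section~\ref{S4}, and Theorems~\ref{MT3} and~\ref{MT1} in Section~\ref{S5}. Appendix~\ref{SA} provides an interpolation inequality, and Appendix~\ref{SB} the properties of Besov curves.

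\section{Notation and conventions}\label{S2}

We write $\chi$ for the characteristic function of $\Om$, with matching indices, and $\varphi_\lambda$ for the standard radial mollifier at scale $\lambda$. Velocities are extended by zero outside the fluid. The Schauder estimates \cite[Chapter 6]{GT} and the basic theory of sets of finite perimeter \cite{Ma} are used freely. We also need two published results.
\begin{itemize}
\item[(F1)] (\cite{ES}) Each $C^3$ Jordan curve is the initial value, attained in $C^2$, of a unique maximal solution to \eqref{PB1}, and this solution is smooth for $t>0$. With respect to $C^3$-convergence of the data, the existence time is lower semicontinuous and the solution is continuous in $C^2$.
\item[(F2)] (\cite{LMS}) There is an absolute constant $C$ such that, in a $(\delta,R)$-flat domain with $\delta\le1/C$, any two points with $|x-y|\le R/C$ are joined by a path of length at most $C|x-y|$.
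\end{itemize}

Smooth solutions to \eqref{PB1} preserve area and satisfy, for divergence free fields $B$,
\begin{equation}\label{ids}
\frac{d}{dt}P(\Om(t))=\int_{\Ga}\kappa V=-\|v\|_2^2,\qquad
\int v\cdot B=-\int_\Ga\kappa\,B\cdot\nu=\int_\Ga\nu\cdot\nabla B\,\nu .
\end{equation}
This motivates the following notion, which is modelled on \cite{CL,FH}. Let $P(\Om_0)<\infty$. A \emph{weak solution} on $[0,T)$ consists of sets $\Om(t)$ with $\chi\in C([0,T),L_1(\R^2))$ and $\chi(0)=\chi_0$, and of a field $v\in L_2((0,T)\times\R^2)$ vanishing outside $\Om(t)$, such that $\p_t\chi+\dv v=0$ in distributions. Moreover, for almost every $t$ there must be a nonnegative measure $\mu_t$ in the variables $(x,\nu)\in\R^2\times\mathbb S^1$ with
\begin{gather}
\int Z\cdot\nu\,d\mu_t=\int_{\Om(t)}\dv Z,\qquad \int v(t)\cdot B=\int\nu\cdot\nabla B\,\nu\,d\mu_t,\label{W1}\\
\mu_t(\R^2\times\mathbb S^1)\le M(t):=P(\Om_0)-\int_0^t\|v\|_2^2\,dt'\label{W2}
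\end{gather}
for all $Z,B\in C^1_c(\R^2,\R^2)$ with $\dv B=0$. In particular $P(\Om(t))\le M(t)$. Classical solutions with $P(\Om_0)<\infty$ are weak solutions.

Let $S$ be a symmetric matrix, $|\nu|=1$, $|\xi|\le1$, and $Z:=2S\xi-(\xi\cdot S\xi)\xi$. Since $|\nu-\xi|^2\le2(1-\xi\cdot\nu)$, we have
\begin{equation}\label{alg}
|\nu\cdot S\nu-Z\cdot\nu|=\big|(\nu-\xi)\cdot S(\nu-\xi)-(\xi\cdot S\xi)(1-\xi\cdot\nu)\big|\le3|S|(1-\xi\cdot\nu).
\end{equation}

Let $0<N\le1/100$ and $L>0$. A Jordan domain $\Om$ is \emph{$(N,L)$-regular} if the following holds at each $x\in\p\Om$. After moving $x$ to $0$, rotating $\nu(x)$ to $e_2$, and dilating by $1/L$, the domain agrees in $(-1,1)^2$ with a subgraph $\{x_2<\eta(x_1)\}$, where $\|\eta\|_{C^{15/2}}\le N$. In this case $|\kappa|\le N/L$. By the maximum principle and the local Schauder estimates, the harmonic extension $u$ of $\kappa$ satisfies
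\begin{equation}\label{press}
|\nabla^ju|\le CNL^{-1-j}\quad\text{in }\Om,\qquad 0\le j\le5,
\end{equation}
together with the corresponding local $C^{11/2}$-bound.

\section{A scale-invariant a priori estimate}\label{S3}

In this section $K\ge1$ is a parameter on which constants may depend, and $L(t):=Kt^{1/3}$. A solution to \eqref{PB1} is \emph{$N$-regular} on $(0,t_0]$ if $\Om(t)$ is $(N,L(t))$-regular for $0<t\le t_0$. Then $|V|\le CNt^{-2/3}$ by \eqref{press}. Integrating along normal trajectories gives, for $t'<t\le t_0$,
\begin{equation}\label{move}
d_H(\Ga(t'),\Ga(t))\le CNt^{1/3},\qquad \Om(t')\triangle\Om(t)\subset\{\operatorname{dist}(\cdot,\Ga(t))\le CNt^{1/3}\}.
\end{equation}

\begin{prop}\label{P1}
There are $A\ge1$ and $c_0,\delta_*>0$, depending only on $K$, with the following property. If a solution to \eqref{PB1} is smooth on $[0,T)$ and $\Om(0)$ is $(\delta,R)$-flat with $\delta\le\delta_*$, then $\Om(t)$ is $(A\delta,L(t))$-regular for $0<t<\min\{T,c_0R^3\}$.
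\end{prop}

\begin{proof}
For parameters $\theta\in(0,1/2)$ and $\Lambda\ge10K$, to be fixed at the end, put $A:=\Lambda\theta^{-1/3}$, $N:=A\delta$, and $c_0:=(10\Lambda)^{-3}$. Being smooth, the solution is $N$-regular for a short time. By a continuity argument it suffices to prove the following: if it is $N$-regular on $(0,t_0]$ with $t_0\le c_0R^3$, then $\Om(t_0)$ is $(N/2,L)$-regular for $L(t_0)\le L\le2L(t_0)$. After rescaling, $t_0=1$ and $R\ge10\Lambda$.

\smallskip\noindent\emph{Step 1: a graph representation.}
Fix a point of $\Ga(1)$. We place the origin at a point of $\Ga(0)$ within distance $CN$ of it, and take $e_2$ to be the direction given by flatness at radius $10\Lambda$. For $t\in[\theta,1]$ we have $\delta\Lambda\le Nt^{1/3}$. Thus \eqref{move} yields
\[
\{x_2<-CNt^{1/3}\}\subset\Om(t)\subset\{x_2<CNt^{1/3}\}\qquad\text{within }B_{9\Lambda}.
\]
At a point of $\Ga(t)\cap B_{8\Lambda}$, the local graph of size $L(t)$ stays in this strip, so its slope is $O(N)$. The corresponding square contains the whole vertical section of the strip through that point. For small $N$ it follows that $\Om(t)$ agrees in $(-5\Lambda,5\Lambda)^2$ with a subgraph $\{x_2<\eta(t,x_1)\}$, where
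\begin{equation}\label{eta}
\|\eta(t)\|_\infty\le CNt^{1/3},\qquad\|\eta(t)\|_{C^{15/2}}\le C_\theta N,\qquad\theta\le t\le1 .
\end{equation}

\noindent\emph{Step 2: the linearized equation.}
Let $\zeta_1,\zeta_2$ be $\Lambda$-dilates of fixed cutoff functions, equal to $1$ on $[-\Lambda,\Lambda]$ and $[-3\Lambda,3\Lambda]$, and supported in $(-2\Lambda,2\Lambda)$ and $(-4\Lambda,4\Lambda)$, respectively. Put $f:=\zeta_2\eta$, and let $h$ be the Poisson extension of $-f''$ to the lower half-plane. Then $\p_2h(\cdot,0)=|\p_1|^3f$. The function $\tilde u(x):=u(x_1,x_2+\eta(x_1))$ satisfies
\[
\Delta\tilde u=2\eta'\p_{12}\tilde u-\eta'^2\p_{22}\tilde u+\eta''\p_2\tilde u,\qquad\tilde u(\cdot,0)=-\eta''(1+\eta'^2)^{-3/2}
\]
on $(-3\Lambda,3\Lambda)\times(-3\Lambda,0)$. By \eqref{press} and \eqref{eta}, the difference $\tilde u-h$ is bounded there by $C_\theta N$. Its Laplacian in $C^{7/2}$ and its trace on $\{x_2=0\}$ in $C^{11/2}$ are bounded by $C_\theta N^2$. The boundary Schauder estimate, rescaled by $\Lambda$, gives
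\[
\|\p_2(\tilde u-h)(\cdot,0)\|_{C^{9/2}(-2\Lambda,2\Lambda)}\le C_\theta N\Lambda^{-1}+C_{\theta,\Lambda}N^2 .
\]
Since $\p_t\eta=\eta'\p_1\tilde u-(1+\eta'^2)\p_2\tilde u$ at $x_2=0$, the same bound holds for $\p_tf+|\p_1|^3f$.

\smallskip\noindent\emph{Step 3: localization.}
With the Hilbert transform $H$ we have $|\p_1|^3=-H\p_1^3$, hence
\[
-[|\p_1|^3,\zeta_1]f=H\big([\p_1^3,\zeta_1]f\big)+[H,\zeta_1]f''' .
\]
On functions supported in $[-2\Lambda,2\Lambda]$, the operator $H$ has norm at most $C\log\Lambda$ in $C^{9/2}(\R)$. So the first term is bounded in this space by $C_\theta N\Lambda^{-1}\log\Lambda$. The kernel of $[H,\zeta_1]$ is smooth, and its derivatives of order $j$ are $O(\Lambda^{-1-j})$. Three integrations by parts bound the second term by $CN\Lambda^{-3}$. Therefore $g:=\zeta_1f$ solves $\p_tg+|\p_1|^3g=F$ on $[\theta,1]\times\R$, with
\[
\sup_t\|F(t)\|_{C^{9/2}}\le C_\theta N\Lambda^{-1}\log\Lambda+C_{\theta,\Lambda}N^2 .
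\]

\noindent\emph{Step 4: conclusion.}
The semigroup $e^{-t|\p_1|^3}$ is uniformly bounded on $L_\infty$, and on the Littlewood--Paley block of frequency $2^j$ its norm is at most $Ce^{-ct8^j}$. Duhamel's formula thus gives $\|g(1)\|_{C^{15/2}}\le C\|g(\theta)\|_\infty+C\sup_t\|F(t)\|_{C^{9/2}}$, with $C$ independent of $\theta$. By \eqref{eta},
\[
\|\eta(1)\|_{C^{15/2}(-\Lambda,\Lambda)}\le N\big(C\theta^{1/3}+C_\theta\Lambda^{-1}\log\Lambda+C_{\theta,\Lambda}N\big).
\]
Passing to tangent coordinates at the chosen point and dilating by $1/L$, $K\le L\le2K$, costs a factor depending only on $K$. The claim follows if we choose first $\theta$ small, then $\Lambda$ large, and finally $\delta_*$ small.
\end{proof}

\section{Proof of Theorem~\ref{MT2}}\label{S4}

We first define the relative energy, which determines the value of $K$. We then construct a solution and derive the relative energy inequality. Theorem~\ref{MT2} is proved at the end of the section.

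\subsection*{The relative energy}
Let $\Om^*$ be smooth and $(N,L)$-regular, with pressure $u^*$. The signed distance $d$ to $\Ga^*$, positive outside, is smooth on $\{|d|\le L/4\}$, and there $|\nabla^jd|\le CL^{1-j}$ for $j\le5$. Fix an even $\omega\in C_c^\infty(-1/4,1/4)$ with $\omega(0)=1$ and $0\le\omega(r)\le1-r^2$ on its support, and set
\[
\xi:=\omega(d/L)\nabla d .
\]
We extend functions $f\in C^4(\overline{\Om^*})$ to $Ef\in C^4_c(\R^2)$ by setting, outside $\Om^*$,
\begin{equation}\label{ext}
Ef(x):=\zeta(d/L)\sum_{j=1}^5a_jf\big(x-(j+1)d\nabla d\big).
\end{equation}
Here $\zeta\in C_c^\infty(-1/20,1/20)$ equals $1$ near $0$, and $\sum_j a_j(-j)^m=1$ for $0\le m\le4$. Then $\bar u:=Eu^*$ satisfies \eqref{press} on $\R^2$ for $j\le4$.

Let $\Om$ be a set of finite measure, let $P(\Om)\le M<\infty$, and let $G\in L_2(\R^2,\R^2)$ satisfy $\dv G=\chi^*-\chi$. Define
\begin{gather*}
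X:=M-\int_\Om\dv\xi\ge0,\qquad Y:=\frac1L\int|\chi-\chi^*|\min\Big\{\frac{|d|}L,1\Big\},\qquad W:=\frac{\|G\|_2^2}{L^3},\\
\cE_0:=M-P(\Om^*)-\int(\chi-\chi^*)\bar u=X+\int(\chi-\chi^*)(\dv\xi-\bar u).
\end{gather*}
As $\dv\xi=\kappa=\bar u$ on $\Ga^*$, we have $|\cE_0-X|\le CY$. Lemma~\ref{LA} provides an absolute constant $C_1\ge1$ with $|\cE_0-X|\le X/2+C_1W$. The \emph{relative energy} $\cE:=\cE_0+2C_1W$ therefore satisfies
\begin{equation}\label{coer}
C^{-1}(X+Y+W)\le\cE\le C(X+W).
\end{equation}
From now on $K:=(16C_1)^{1/3}$, so that the constants of Section~\ref{S3} are absolute.

\subsection*{Construction of a solution}

\begin{lemma}\label{L1}
If $\Om_0$ is a $(\delta,R)$-flat Jordan domain and $\delta$ is sufficiently small, then there is a $C\delta$-regular classical solution on $(0,cR^3]$. Moreover, $d_H(\Ga(t),\Ga_0)\le C\delta t^{1/3}$, and $\Om(t)$ is $(C\delta,R/2)$-flat.
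\end{lemma}

\begin{proof}
Let $f_\lambda:=\chi_0*\varphi_\lambda$ with $\lambda\le R/20$, and let $x\in\Ga_0$. On $B_{10\lambda}(x)$, after dilation by $1/\lambda$, the function $f_\lambda$ is $C\delta$-close in $C^2$ to the mollification of a half-plane. Hence, for $|m-1/2|<\delta$, the set $O_\lambda:=\{f_\lambda>m\}$ is there the subgraph of a smooth function with rescaled $C^2$-norm at most $C\delta$. In particular $d_H(\p O_\lambda,\Ga_0)\le C\delta\lambda$, and $O_\lambda\triangle\Om_0$ lies within distance $C\delta\lambda$ of $\Ga_0$. Each $x\in\Ga_0$ is close to exactly one component of $\p O_\lambda$, and this component is locally constant in $x$. Thus $O_\lambda$ is a smooth Jordan domain. It is $(C\delta,R/2)$-flat: use the $C^2$-bound for radii below $\lambda$, and the flatness of $\Om_0$ for larger radii.

The coarea formula gives $\int_0^1P(\{f_\lambda>m\})\,dm\le P(\Om_0)$. By lower semicontinuity and Fatou's lemma we can choose $m$ and $\lambda_j\to0$ with $P(O_{\lambda_j})\to P(\Om_0)$.

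Let $\Om^j$ be the solution given by (F1) with initial value $O_{\lambda_j}$. After an arbitrarily small shift in time it is smooth up to $t=0$, and $\Om^j(0)$ is $(C\delta,R/4)$-flat. By Proposition~\ref{P1} it is $C\delta$-regular as long as it exists and $t\le cR^3$. Bounded families of $(N,L)$-regular curves are precompact in $C^7$, and their limits are $(N,L)$-regular. So (F1) shows that $\Om^j$ exists up to time $cR^3$. By (F1) and a diagonal argument, a subsequence converges at all positive times to a $C\delta$-regular solution $\Om(t)$.

By \eqref{move}, $d_H(\Ga(t),\Ga_0)\le C\delta t^{1/3}$, and $\Om(t)\triangle\Om_0$ lies within the same distance of $\Ga_0$. This gives the flatness of $\Om(t)$ as above. It also gives $|\Om(t)\triangle\Om_0|\to0$, because $\Ga_0$ has no point of Lebesgue density one and is therefore a null set. Finally $P(\Om(t))\le P(\Om_0)$ by \eqref{ids}, and lower semicontinuity yields \eqref{IC}.
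\end{proof}

\subsection*{The relative energy inequality}
For any $N$-regular solution, \eqref{ids} and \eqref{press} give $-\frac d{dt}P(\Om(t))=\|v\|_2^2\le CN^2P(\Om(t))/t$. Hence
\begin{equation}\label{growth}
P(\Om(t))+t\|v(t)\|_2^2=O(t^{-CN})\qquad\text{as }t\to0 .
\end{equation}

Let $\Om^*$ be the solution from Lemma~\ref{L1}. It is $N$-regular for some small $N$. Let $\Om$ be a second solution with the same initial value, which is either a weak solution, with $M$ as in \eqref{W2}, or an $N$-regular classical solution, with $M(t):=P(\Om(t))$. In both cases $M'=-\|v\|_2^2$, the identities \eqref{W1} hold, and $v,v^*\in L_1((0,t),L_2)$. Let $G(t)$ be the $L_2$-projection of $\int_0^t(v-v^*)\,dt'$ onto gradient fields, so that $\dv G=\chi^*-\chi$. We form the above quantities with $L=L(t)$, and put
\[
b:=-\nabla\bar u,\qquad D:=\int_{\Om(t)}|v-b|^2 .
\]

\begin{prop}\label{P2}
There are an absolute constant $C_2$ and a time $t_1>0$ such that $\cE$ is locally absolutely continuous on $(0,t_1)$ and
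\begin{equation}\label{REI}
\cE'+\frac D2+\frac W{L^3}\le\frac{C_2N}t\,\cE\qquad\text{almost everywhere.}
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: auxiliary fields.}
On $\Ga^*$ let $\tau$ be the unit tangent and $\p_s$ the arc length derivative, so that $\p_s\nu=\kappa\tau$ and $\p_s\tau=-\kappa\nu$. Along normal trajectories the curvature changes at the rate $-\p_s^2V-\kappa^2V$. Hence the harmonic function $\p_tu^*$ has the boundary values
\begin{equation}\label{ut}
\p_tu^*=V^2-\p_s^2V-\kappa^2V .
\end{equation}
We apply the maximum principle and the Schauder estimates to $\p_tu^*$, and differentiate \eqref{ext}, using $\p_td=-V(x-d\nabla d)$ and $L'\le CL^{-2}$. This gives $|\nabla^j\p_t\bar u|\le CNL^{-4-j}$ on $\R^2$ for $j=0,1$.

We next construct, for each small $t$, a field $B\in C^3_c(\R^2,\R^2)$ with
\begin{equation}\label{B}
\dv B=0,\qquad B=b\ \text{ in }\Om^*,\qquad|\nabla^jB|\le CNL^{-2-j},\quad0\le j\le3 .
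\end{equation}
Since $\Om^*(t)$ is simply connected, $b=\nabla^\perp\psi$ there. We claim that $\psi$ is Lipschitz continuous for the Euclidean distance, with constant $CNL^{-2}$. For points at distance at most $R/C$ this follows from (F2) and \eqref{press}. For the other pairs, fix a connected finite union of segments $F\subset\Om_0$ which is $R/(2C)$-dense in $\Om_0$. For small $t$, the set $F$ is $R/C$-dense in $\Om^*(t)$ and stays at a fixed positive distance from $\Ga^*(t)$. Interior estimates then give $\operatorname{osc}_F\psi\le C_FN/L\le NR/L^2$, and the claim follows.

Extend $\psi$ to a compactly supported function with the same Lipschitz constant, and let $\hat\psi$ be its mollification at scale $L$. Then $|\nabla^j(\psi-\hat\psi)|\le CNL^{-1-j}$ in $\Om^*$ for $0\le j\le4$, and $B:=\nabla^\perp(\hat\psi+E(\psi-\hat\psi))$ satisfies \eqref{B}. This field is only used at fixed times.

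\smallskip\noindent\emph{Step 2: the derivative of $\cE_0$.}
The continuity equations and \eqref{ids} give
\begin{align*}
\cE_0'&=-\int v\cdot(v-b)-\int(\chi-\chi^*)\p_t\bar u\\
&=-D-\int_\Om(b-B)\cdot(v-b)-\int v\cdot B+\int_\Om B\cdot b-\int(\chi-\chi^*)\p_t\bar u .
\end{align*}
Let $S$ be the symmetric part of $\nabla B$, and $Z:=2S\xi-(\xi\cdot S\xi)\xi$. By \eqref{W1} and \eqref{alg}, applied to both solutions,
\[
\Big|\int v\cdot B-\int_\Om\dv Z\Big|\le CNL^{-3}X,\qquad\int_{\Om^*}B\cdot b=\int_{\Om^*}\dv Z .
\]
Moreover $|b-B|\le CNL^{-2}\min\{d_+/L,1\}$, so that $\int_\Om|b-B|^2\le CN^2L^{-3}Y$. Consequently,
\begin{equation}\label{E0}
\cE_0'\le-\tfrac34D+CNL^{-3}(X+Y)+\int(\chi-\chi^*)g,\qquad g:=B\cdot b-\dv Z-\p_t\bar u .
\end{equation}

We show that $g=0$ on $\Ga^*$. There $B=b=V\nu+U\tau$ with $U=-\p_s\kappa$. Extend $\nu$ and $\tau$ constantly along normals. Since $\omega'(0)=0$,
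\[
\dv Z=2\p_sS_{\nu\tau}+\kappa S_{\nu\nu}+\p_\nu S_{\nu\nu}\qquad\text{on }\Ga^* .
\]
In $\Om^*$ the matrix $S=-\nabla^2u^*$ is trace free and divergence free. Thus $S_{\nu\nu}=-S_{\tau\tau}$ and $\p_\nu S_{\nu\nu}=-\p_sS_{\nu\tau}-2\kappa S_{\nu\nu}$. Also $S_{\nu\tau}=\nu\cdot\p_sB=\p_sV-\kappa U$ and $S_{\tau\tau}=\tau\cdot\p_sB=\p_sU+\kappa V$. Therefore
\[
\dv Z=\p_sS_{\nu\tau}+\kappa S_{\tau\tau}=\p_s^2V+U^2+\kappa^2V .
\]
Together with $B\cdot b=V^2+U^2$ and \eqref{ut}, this gives $g=0$ on $\Ga^*$. As $|g|+L|\nabla g|\le CNL^{-4}$, the last integral in \eqref{E0} is at most $CNL^{-3}Y$.

\smallskip\noindent\emph{Step 3: the derivative of $W$.}
The field $G$ is curl free and belongs to $H^1$, so $(\dv G)G=\dv(G\otimes G-\frac12|G|^2I)$. Hence
\[
\frac d{dt}\|G\|_2^2=2\int_\Om G\cdot(v-b)-2\int(\dv G)\,G\cdot b\le2\|G\|_2D^{1/2}+CNL^{-3}\|G\|_2^2 .
\]
Since $(L^{-3})'=-K^3L^{-6}$ and $K^3=16C_1$, Young's inequality yields
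\[
2C_1W'\le\tfrac14D+\big(16C_1^2-32C_1^2+CN\big)L^{-3}W .
\]
Adding this to \eqref{E0} and using \eqref{coer} proves \eqref{REI}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
We choose $\delta_0$ small, and then $\delta_1$ much smaller. Part (i) is Lemma~\ref{L1}. Denote that solution by $\Om^*$.

\smallskip\noindent\emph{Part (ii).}
Let $\Om$ be a classical solution which is $(\delta_0,R')$-flat at times $t_j\to0$. We apply Proposition~\ref{P1} starting from $t_j$ and let $j\to\infty$. This shows that, for a short time, $\Om$ and $\Om^*$ are both $N$-regular with $N=C\delta_0$.

By \eqref{move}, up to null sets, $\Om_0$ agrees with each of $\Om(t)$ and $\Om^*(t)$ outside the $CNL$-neighborhood of its boundary. Hence $d_H(\Ga(t),\Ga^*(t))\le CNL$. Rescale to $L=1$. Then $\Ga(t)$ is the normal graph over $\Ga^*(t)$ of a function $h$ with $\|h\|_{C^2}\le CN$, and
\[
X\le C\|h\|_{H^1}^2,\qquad\|h\|_2^2\le CY .
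\]
The formula for the curvature of a normal graph gives
\[
(u-\bar u)|_{\Ga(t)}=-\p_s^2h+O(N)\big(|h|+|\p_sh|+|\p_s^2h|\big).
\]
Divide $\Ga^*$ into arcs $I$ of length between $1/8$ and $1/4$. Since $\nabla(u-\bar u)=b-v$ in $\Om$, the trace and Poincar\'e inequalities provide constants $m_I$ with $\sum_I\|u-\bar u-m_I\|^2_{L_2(I)}\le CD$. For any constant $m$ we have $\|h\|_{H^2(I)}\le C(\|\p_s^2h+m\|_{L_2(I)}+\|h\|_{L_2(I)})$. For small $N$ it follows that $X\le C\|h\|_{H^2}^2\le C(D+Y)$.

By Lemma~\ref{LA} and \eqref{coer}, this reads $\cE\le C(L^3D+W)$ in the original variables. For small $N$, \eqref{REI} thus gives $\cE'\le-c_1\cE/t$ with an absolute $c_1>0$, so $t^{c_1}\cE$ is nonincreasing. On the other hand, $X\le2P(\Om(t))$ and \eqref{growth} give $\cE=O(t^{-CN})$. If $CN<c_1$, then $\cE=0$ and $\Om(t)=\Om^*(t)$ for small $t$. By (F1) the solutions agree afterwards.

For the last assertion of (ii), the compactness argument of Lemma~\ref{L1} shows that every subsequence of $(\Om^j)$ has a further subsequence converging to a $C\delta$-regular solution with $|\Om(t)\triangle\Om_0|\to0$. The preceding argument used only this part of \eqref{IC}, so the limit is $\Om^*$.

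\smallskip\noindent\emph{Part (iii).}
Now $N=C\delta$. Let $\Om$ be a weak solution, $P_0:=P(\Om_0)$, and $f:=\chi(t)-\chi_0=-\dv\int_0^tv\,dt'$. Then
\[
\|f\|_2\le\|f-f*\varphi_\lambda\|_2+\|f*\varphi_\lambda\|_2\le C(\lambda P_0)^{1/2}+C\lambda^{-1}(tP_0)^{1/2}.
\]
Taking $\lambda=t^{1/3}$ gives $|\Om(t)\triangle\Om_0|\le CP_0t^{1/3}$. By \eqref{W2} and \eqref{Q},
\[
\int_0^t\|v\|_2^2\,dt'\le P_0-P(\Om(t))=O(t^{\sigma/3}).
\]
The same holds for $\Om^*$, and so $W=O(t^{\sigma/3})$. Since $\|\nabla\dv\xi\|_2^2\le CP_0L^{-3}$, also
\[
X=M-P(\Om^*)-\int(\chi-\chi^*)\dv\xi\le P_0-P(\Om^*)+C(P_0W)^{1/2}=O(t^{\sigma/6}).
\]
If $\delta\le\sigma\delta_1$ with $\delta_1$ small, then $C_2N<\sigma/6$. The function $t^{-C_2N}\cE$ then tends to $0$ as $t\to0$, and it is nonincreasing by \eqref{REI}. Thus $\cE=0$ for small $t$, which means that $\Om(t)=\Om^*(t)$ and $M(t)=P(\Om^*(t))$.

Suppose that these two identities hold up to a time $t_*>0$ beyond which both solutions exist. Then both are weak solutions starting at $t_*$ from the smooth domain $\Om^*(t_*)$. That domain is flat with an arbitrarily small constant. It satisfies \eqref{Q} with $\sigma=1$, by the divergence theorem for a smooth extension of its normal of length at most $1$. Hence the identities persist beyond $t_*$, which completes the proof.
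\end{proof}

\section{Proof of Theorems~\ref{MT3} and~\ref{MT1}}\label{S5}

\subsection*{Two model domains}
Given $a\in B_1$, let $\Sigma$ be the two-sheeted covering of $\R^2\setminus\{a\}$ with the flat metric. We identify the complement of the ray $a+[0,\infty)e_2$ with one sheet. We use two smooth families of immersions $c_w:\R\to\R^2\setminus\{a\}$, $0\le w\le w_0$. In both, $c_w(s)=(s,0)$ for $|s|\ge1$, and $c_w([-1,1])$ lies in the closed lower half of the unit disc and is horizontal near its ends. For $w>0$ the curve $c_w$ is embedded and misses the ray. The curve $c_0$ contains an ascending vertical segment centered at $z_0:=(0,-1/4)$, with the fluid on its right.
\begin{itemize}
\item[(K)] \emph{The keyhole.} Here $a=(0,-3/4)$. The curve $c_0$ arrives in $\{x_1\le0\}$, descends along the vertical segment, goes once around $a$, ascends along the same segment, and leaves in $\{x_1\ge0\}$. It touches itself only on the ray. We obtain $c_w$ by moving the parts that touch the ray a distance $w$ into the fluid, using a fixed cutoff function.
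\item[(V)] \emph{The valley.} Here $a=(0,1/2)$, and $c_0$ is embedded with nondecreasing first component. We set $c_w:=c_0+w\psi e_1$, where $\psi\in C_c^\infty(-1,1)$ has positive derivative wherever $c_0'$ is vertical. Thus $c_w$ is a smooth graph for $w>0$.
\end{itemize}
Let $U_w$ be the domain below $c_w$. As $w\to0$ it converges to a simply connected domain $U_0\subset\Sigma$ whose boundary is smooth and embedded in $\Sigma$. By conformal mapping to a disc, there is exactly one harmonic function $u_0$ in $U_0$ with finite Dirichlet integral and boundary values $\kappa$, and $|u_0|\le\|\kappa\|_\infty$. Put $V_0:=-\p_\nu u_0$. We write $V_+$ for $V_0$ on the ascending wall and, in case (K), $V_-$ for $V_0$ on the descending wall.

\begin{lemma}\label{L2}
The curve $c_0$ can be chosen so that there is a point $z_*$, near which all walls are straight and vertical, with $V_+(z_*)+V_-(z_*)>0$ in case {\rm(K)} and $\p_2V_+(z_*)>0$ in case {\rm(V)}.
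\end{lemma}

\begin{proof}
Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $(-\infty,-1]$ and $\beta=1$ on $[1,\infty)$. Replace the ascending wall by the small step $x_1=\e^{5/2}\beta((x_2+1/4)/\e)$, and shift the rest of the curve, up to its horizontal part, accordingly. For small $\e$ this leaves a curve of the same type, whose vertical segment lies below the step. The curvature, and hence $u_0$, is bounded uniformly in $\e$. Thus $V_-$ stays bounded near $z_0$.

On the modified wall $|\kappa|\le C\e^{1/2}$. Comparison with harmonic measure in a fixed half-disc gives $|u_0|\le C\e^{1/2}+Cx_1$ near $z_0$, to the right of the wall. So $\Pi_\e(z):=\e^{-1/2}u_0(z_0+\e z)$ satisfies $|\Pi_\e(z)|\le C+C\e^{1/2}|z|$. By the Schauder estimates, $\Pi_\e$ converges locally smoothly up to the boundary to the bounded harmonic function $\Pi$ on $\{z_1>0\}$ with boundary values $\beta''$. For $z_2<-1$,
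\[
\p_1\Pi(0,z_2)=\frac1\pi\int\frac{\beta''(y)}{(y-z_2)^2}\,dy=\frac2\pi\int\frac{\beta'(y)}{(y-z_2)^3}\,dy ,
\]
which is positive and has positive derivative. Below the step $V_+=\e^{-1/2}\p_1\Pi_\e$. Hence $z_*:=z_0-2\e e_2$ has the required properties for small $\e$.
\end{proof}

We fix such a curve $c_0$ and form the family $c_w$ from it.

\subsection*{The initial data}
Start from a smooth bounded convex domain in the lower half-plane which contains the lower half of $B_2$. Fix $w>0$ and an integer $k_0=k_0(w)\ge3$, and put $x^k:=(2^{-k},0)$. For $k=k_0,k_0+1,\dots$ we proceed as follows. Choose $\xi_k\in C_c^\infty(\R^2,\R^2)$ with $|\xi_k|\le1$ which equals the outer normal on the boundary of the smooth domain constructed so far, and equals $e_2$ near $x^k$. Then choose $\ell_k>0$ so small that
\begin{equation}\label{ell}
k\ell_k\le\min\{2^{-k}/100,\ \ell_{k-1}\},\qquad\xi_k=e_2\text{ on }B_{k\ell_k}(x^k),\qquad\ell_k\|\nabla\dv\xi_k\|_2\le1 ,
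\end{equation}
where $\ell_{k_0-1}:=1$. Finally, replace the domain inside $B_{\ell_k}(x^k)$ by $x^k+\ell_kU_w$. We denote the limit domain by $\Om_0^w$.

Its boundary is smooth except at the origin. It has a parametrization of the form
\begin{equation}\label{lac}
\gamma=\gamma_{\rm sm}+\sum_k\ell_k\,g_k\big((\cdot-s_k)/\ell_k\big),
\end{equation}
where $\gamma_{\rm sm}$ is smooth and the $g_k$ are bounded in $C^3$ and supported in a fixed interval. This map is bi-Lipschitz, because $c_w$ is, and because the $j$-th and $k$-th modified intervals have distance at least $10(\ell_j+\ell_k)$. Since $\ell_{k+1}\le\ell_k/2$, the second differences of $\gamma'$ with step $h\in(0,1)$ are bounded in $L_p$ by
\[
Ch^2+C\sum_k\ell_k^{1/p}\min\{1,(h/\ell_k)^2\}\le Ch^{1/p}.
\]
Hence every function of the form \eqref{lac} belongs to $B^{1+1/p}_{p,\infty}$ for $1\le p<\infty$.

\subsection*{The initial velocity}
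Suppose that \eqref{PB} has a classical solution on some interval $(0,T_w)$ for each datum $\Om_0^w$, $0<w\le w_0<1$. Choose $k\ge\max\{k_0,1/w\}$ with $\ell_k^3<T_w$. Translate $x^k$ to $0$, and rescale space by $\ell_k^{-1}$ and time by $\ell_k^{-3}$. We obtain solutions $\Om_w(t)$, $0<t\le1$, whose initial values agree with $U_w$ in $B_{1/w}$.

\begin{lemma}\label{L3}
Let $\phi_w\to\phi$ in $C^1$ as $w\to0$, with supports in a fixed compact subset of $\R^2\setminus\{a\}$. Then
\[
\frac1{\sqrt w}\int\big(\chi_w(\sqrt w)-\chi_w(0)\big)\phi_w\to\int_{\p U_0}V_0\,\phi\qquad\text{as }w\to0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: lifting.}
By \eqref{IC} and lower semicontinuity, the length of $\Ga_w(t)$ outside any neighborhood of $\Ga_w(0)$ tends to $0$ as $t\to0$. Being connected, $\Ga_w(t)$ lies in any such neighborhood for small $t$. So $\overline{\Om_w(t)}$ misses the ray for small $t$, and we regard it as a subset of $\Sigma$. Since it is simply connected, this lift continues smoothly until $\Ga_w(t)$ reaches $a$.

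Fix $\varrho>0$ such that $B_{2\varrho}(a)\subset B_2$ does not meet $c_0$. We define a smooth field $\xi$ on $\Sigma$ with $|\xi|\le1$. Over the complement of $B_2$ it is the pullback of the rescaled $\xi_k$. Over $B_2$ it is a field independent of $w$ which equals $e_2$ near $\p B_2$, equals the outer normal on $\p U_0$, and vanishes over $B_\varrho(a)$. By \eqref{ell}, $\|\nabla\dv\xi\|_{L_2(\Sigma)}\le C$, and on each compact set $\xi$ is independent of $w$ for small $w$. Put
\[
X(t):=\int_{\Ga_w(t)}(1-\xi\cdot\nu)=P(\Om_w(t))-\int_{\Om_w(t)}\dv\xi .
\]
At $t=0$ the integrand vanishes except on the copies of $c_w$ with index $j\ge k$. It is $O(w)$ on the $k$-th copy, and the later copies have total length $O(1/k)$. Thus $X(0)\le Cw$. As long as the lift exists, \eqref{IC} and \eqref{ids} give
\[
X(t)+\int_0^t\|v\|_2^2\,dt'=X(0)-\int_0^t\!\!\int v\cdot\nabla\dv\xi\,dt' ,
\]
and therefore
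\begin{equation}\label{Xs}
X(t)+\int_0^t\|v\|_2^2\,dt'\le C(w+t).
\end{equation}
By conservation of area, $\Ga_w(t)$ is not contained in $B_\varrho(a)$. If it met $B_{\varrho/2}(a)$, we would thus have $X(t)\ge\varrho/2$. For small $w$, the lift therefore exists and \eqref{Xs} holds on $[0,\sqrt w]$.

\smallskip\noindent\emph{Step 2: the limit velocity.}
By \eqref{Xs}, the averages $\bar v_w:=w^{-1/2}\int_0^{\sqrt w}v\,dt$ are bounded in $L_2(\Sigma)$. Let $\bar v$ be a weak limit point. The continuity equation and \eqref{Xs} show that $\chi_w(t)\to\chi_{U_0}$ in distributions, uniformly for $t\le\sqrt w$. As these are characteristic functions, the convergence also holds in $L_{1,\rm loc}(\Sigma)$. In particular $\bar v=0$ outside $U_0$.

For $0\le f\in C_c^\infty(U_0)$ we have, uniformly in $t\le\sqrt w$,
\[
\int_{\Ga_w(t)}f\le\int_{\Om_w(t)}\dv(f\xi)+\|f\|_\infty X(t)\to0 .
\]
Since $\Ga_w(t)$ is connected, every compact subset of $U_0$ lies in $\Om_w(t)$ for small $w$ and all $t\le\sqrt w$. Hence $\bar v=-\nabla\hat u$ in $U_0$, with a harmonic function $\hat u$.

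Let $B=\nabla^\perp f$ with $f\in C_c^\infty(\Sigma)$, and form $Z$ from $\xi$ and the symmetric part of $\nabla B$. By \eqref{ids} and \eqref{alg}, $\int v\cdot B=\int_{\Om_w(t)}\dv Z+O(X(t))$. In the limit,
\[
-\int_{\p U_0}\hat u\,B\cdot\nu=\int\bar v\cdot B=\int_{U_0}\dv Z=\int_{\p U_0}\nu\cdot\nabla B\,\nu=-\int_{\p U_0}\kappa\,B\cdot\nu .
\]
Here $B\cdot\nu$ is, up to sign, the tangential derivative of $f$. So $\hat u-\kappa$ is constant on the connected curve $\p U_0$, and $\bar v=-\nabla u_0$. The expression in the lemma equals $\int_\Sigma\bar v_w\cdot\nabla\phi_w$, which converges to $-\int_{U_0}\nabla u_0\cdot\nabla\phi=\int_{\p U_0}V_0\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT3}]
Let $\phi\ge0$ be smooth, with $\phi(z_*)>0$ and with support so close to $z_*$ that the properties in Lemma~\ref{L2} hold on it.

(i) Take the family (K), and suppose that every $\Om_0^w$ admits a classical solution. On the support of $\phi$, the complement of $U_w$ is a strip of width $2w$. Since $\chi_w\le1$ in the plane,
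\[
\int\big(\chi_w(\sqrt w)-\chi_w(0)\big)\phi\le Cw .
\]
Lemma~\ref{L3} gives $\int(V_++V_-)\phi\,dx_2\le0$, contradicting Lemma~\ref{L2}. Thus some $\Om_0^w$ admits no classical solution.

(ii) Take the family (V). Near the origin, $\p\Om_0^w$ is a Lipschitz graph whose constant does not depend on $k_0$. If $k_0(w)$ is large, the rays from $(0,-1)$ meet it uniformly transversally. Then $\Om_0^w$ is star-shaped with respect to $(0,-1)$, and its radial function is Lipschitz continuous and, by the implicit function theorem, of the form \eqref{lac}.

Suppose that every $\Om_0^w$ admits a classical solution which is star-shaped with respect to this point. In the rescaled variables this means that $\nu\cdot R_w\ge0$ on $\Ga_w(t)$, where $R_w(z):=e_2+x^k+\ell_kz=e_2+O(w)$ locally in $C^2$. Put $\phi_w:=\dv(\phi R_w)$, so that $\phi_w\to\p_2\phi$ in $C^1$. Then
\[
\int\chi_w(\sqrt w)\,\phi_w\ge0,\qquad\int\chi_w(0)\,\phi_w=\int_{\p U_w}\phi\,\nu\cdot R_w\le Cw .
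\]
Lemma~\ref{L3} gives $0\le\int V_+\p_2\phi\,dx_2=-\int\phi\,\p_2V_+\,dx_2$, again contradicting Lemma~\ref{L2}. A translation moves the center to the origin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT1}]
In case (i), Lemma~\ref{LB} allows us to apply Theorem~\ref{MT2}~(i) and~(iii) with arbitrarily small $\delta$. Since classical solutions are weak solutions, all assertions follow. In case (ii) we have $B^{1+1/p}_{p,\infty}\subset B^s_{p,q}$, and Theorem~\ref{MT3}~(i) applies.
\end{proof}

\appendix

\section{An interpolation inequality}\label{SA}

We use the notation from the beginning of Section~\ref{S4}.

\begin{lemma}\label{LA}
For each $\theta>0$ there is $C_\theta$, depending only on $\theta$, such that $Y\le\theta X+C_\theta W$.
\end{lemma}

\begin{proof}
By scaling, $L=1$. Let $0<\varrho\le1/10$. The measure $\mathsf e:=(1-\xi\cdot\nu)\mathcal H^1$ on the reduced boundary of $\Om$ has mass at most $X$.

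\smallskip\noindent\emph{The region $|d|\ge\varrho$.}
Consider the squares $Q$ of a grid of mesh $\varrho^4$ which meet this region, and let $m_Q:=|Q\cap(\Om\triangle\Om^*)|$. On $2Q$ we have $|d|\ge\varrho/2$. So $1-\xi\cdot\nu\ge\varrho^2/4$ there, and $\chi-\chi^*$ has one sign. If $m_Q\le|Q|/2$, the relative isoperimetric inequality gives $m_Q\le C\varrho^4P(\Om;Q)\le C\varrho^2\mathsf e(Q)$. Otherwise, testing $\dv G=\chi^*-\chi$ with a cutoff function gives $|Q|\le C\|G\|_{L_2(2Q)}$, and so $m_Q\le C\varrho^{-8}\|G\|^2_{L_2(2Q)}$. Hence this region contributes at most $C\varrho^2X+C_\varrho W$ to $Y$.

\smallskip\noindent\emph{The region $|d|<\varrho$.}
We use the coordinates $(s,r)$, where $s$ is arc length on $\Ga^*$ and $r=d$. Their Jacobian is $J=1+\kappa r$. Let $\phi\in C_c^\infty(-2\varrho,2\varrho)$ be even, nonincreasing on $(0,\infty)$, and equal to $1$ on $[-\varrho,\varrho]$. Put
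\[
h(s):=\int(\chi-\chi^*)(s,r)\,\phi(r)\,dr .
\]
The positive part of the measure $\p_r\chi$ is at most $C\mathsf e$. So, outside a set of $s$ of measure at most $CX$, the slice $\chi(s,\cdot)$ is nonincreasing on $(-2\varrho,2\varrho)$. For such slices $\int_{-\varrho}^\varrho|\chi-\chi^*||r|\,dr\le h(s)^2$. This region therefore contributes at most $C\|h\|_2^2+C\varrho^2X$ to $Y$.

Write $\alpha:=\nu\cdot\nabla d$. Then $1-\alpha\le2(1-\xi\cdot\nu)$, and $(1-\alpha^2)^{1/2}\le\lambda'\alpha+2(1-\alpha)/\lambda'$ for $0<\lambda'\le1$. Taking $\lambda'=\lambda/J$ gives the inequality of measures
\[
|\p_s\chi|\le-\lambda\,\p_r\chi+C\lambda^{-1}\mathsf e,\qquad0<\lambda\le1/2 .
\]
Divide $\Ga^*$ into arcs $I$ of length between $\varrho$ and $2\varrho$, and let $Q_I:=I\times(-2\varrho,2\varrho)$. Integrating the last inequality against $\phi$ over $Q_I$ yields
\[
\operatorname{osc}_Ih\le2\lambda\varrho+C\lambda^{-1}\mathsf e(Q_I).
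\]
If $\mathsf e(Q_I)\le\varrho/4$, we optimize in $\lambda$. Otherwise we use $|h|\le2\varrho$. In both cases $(\operatorname{osc}_Ih)^2\le C\varrho\,\mathsf e(Q_I)$. Let $f\ge0$ be a bump function on $I$ with integral $1$. Testing $\dv G=\chi^*-\chi$ with $f(s)\phi(r)/J$ gives $|\int fh\,ds|\le C_\varrho\|G\|_{L_2(Q_I)}$. Summing over $I$, we get $\|h\|_2^2\le C\varrho^2X+C_\varrho W$.

Altogether $Y\le C\varrho^2X+C_\varrho W$, and $\varrho$ is arbitrarily small.
\end{proof}

\section{Geometric properties of Besov curves}\label{SB}

\begin{lemma}\label{LB}
Let $(s,p,q)$ be as in Theorem~{\rm\ref{MT1}~(i)} and $\Om_0\in\cJ^s_{p,q}$. Then for each $\delta\in(0,1/2)$ there is $R>0$ such that $\Om_0$ is $(\delta,R)$-flat. Moreover, \eqref{Q} holds with $\sigma=1/(2p+1)$.
\end{lemma}

\begin{proof}
The parametrization $\gamma$ belongs to $B^{1+1/p}_{p,q'}$ for some $q'<\infty$. This space embeds in $B^1_{\infty,\infty}$, and smooth functions are dense in it. Hence there is $h_0\in(0,1)$ with
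\[
|\gamma(a+h)+\gamma(a-h)-2\gamma(a)|\le\e h\quad\text{for }a\in\bT,\ 0<h\le h_0,\qquad\e:=c_\gamma\delta/100 .
\]
By dyadic subdivision, $\gamma$ differs on $[a-h,a+h]$ from its affine interpolant by at most $\e h$.

Fix $a$ and $r\le R:=c_\gamma h_0/10$, and put $m(h):=|\gamma(a+h)-\gamma(a-h)|/2\ge c_\gamma h$. Let $h\le h_0$ be the largest number with $m(h)=4r$. For $h\le h'\le h_0$ we have $|\gamma(a\pm h')-\gamma(a)|\ge m(h')-\e h'\ge3r$. By \eqref{AC}, parameters at distance greater than $h_0$ from $a$ are mapped outside $B_{3r}(\gamma(a))$ as well. So only the arc $\gamma([a-h,a+h])$ meets $B_{2r}(\gamma(a))$. This arc stays within distance $2\e h<\delta r$ of a line through $\gamma(a)$, and it crosses the disc from one side to the other. The winding numbers of $\gamma$ on the two sides of the strip therefore differ by one. This proves flatness.

With $\alpha:=1/(2p)$ we have $\gamma'\in B^\alpha_{1,\infty}$, so $\|\gamma'-\gamma'*\varphi_\lambda\|_1\le C\lambda^\alpha$ for $\lambda\le1$. Regard the outer normal $\nu$ as a function of the parameter, and put $\xi(\gamma(a)):=\nu*\varphi_\lambda(a)$. By \eqref{AC} this field has Lipschitz constant at most $C/\lambda$ on $\Ga_0$. Extend it to a compactly supported field with $|\xi|\le1$ and Lipschitz constant at most $C/\lambda$. By Green's formula and the symmetry of the mollifier,
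\[
P(\Om_0)-C\lambda^\alpha\le\int_\bT|\gamma'|-C\lambda^\alpha\le\int_{\Om_0}\dv\xi\le P(F)+C\lambda^{-1}|F\triangle\Om_0| .
\]
If $0<|F\triangle\Om_0|\le1$, the choice $\lambda^{1+\alpha}=|F\triangle\Om_0|$ gives \eqref{Q} with $\sigma=\alpha/(1+\alpha)$. The other cases are trivial.
\end{proof}

\end{document}
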